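\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bh}{{\mathbf h}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}\ }

\begin{document}

\title[Stability of Minkowski space in massive gravity]
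{Global stability of Minkowski space in ghost-free massive gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Minkowski space is nonlinearly stable in the massive gravity
theory of de Rham, Gabadadze and Tolley, for every positive graviton mass and
all values of the other parameters. Small compatible data, with no symmetry,
give unique global smooth solutions. These decay like $t^{-3/2}$, are causally
geodesically complete, and scatter to solutions of the Fierz--Pauli equations.
The theory can be viewed as a wave equation in a waveguide with a discrete base, in
which the flat reference metric is a Dirichlet condition. The results also hold
for several metrics coupled along a tree and with toroidal extra dimensions.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy problem for massive gravity. In the
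theory of de Rham, Gabadadze and Tolley \cite{dRGT} the unknown is a Lorentzian
metric $g$ on $\R^{1+3}$, and the field equations are the Euler--Lagrange
equations of
\begin{equation}\label{drgt}
\int\Bigl(R_g+2m^2\bigl(e_2(\cK)+\kappa_3e_3(\cK)+\kappa_4e_4(\cK)\bigr)\Bigr)\vol_g,
\qquad \cK=1-\sqrt{g^{-1}\eta}.
\end{equation}
Here $\eta=\operatorname{diag}(-1,1,1,1)$, $R_g$ is the scalar curvature, $e_k$
is the $k$th elementary symmetric function of the eigenvalues, and the square
root is the one near the identity. The mass $m>0$ and the real numbers
$\kappa_3,\kappa_4$ are arbitrary.

One can regard \eqref{drgt} as Einstein's action in a waveguide whose base
consists of two points, with the potential in place of the transverse
derivatives (see \cite{AGS}, \cite{dRMT}). One point carries $g$. At the other
the metric is held equal to $\eta$, which is a Dirichlet condition. We shall
allow a more general base. Fix a finite tree with root $o$, let $V$ be the set
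of its other vertices, and let $\sigma'$ be the parent of $\sigma\in V$. Fix
also a flat torus $\T^d$, $d\ge0$, and put
$$\Omega=\T^d\times V,\qquad n=3+d.$$
The unknowns are metrics $g_\sigma=\eta+u_\sigma(t,x,y)$ on
$\R\times\R^3\times\T^d$, where $\eta$ is now the flat product metric. The action
is
\begin{equation}\label{action}
\sum_{\sigma\in V}\int\Bigl(R_{g_\sigma}+2m_\sigma^2\Bigl(e_2(\cK_\sigma)
+\sum_{k=3}^{n+1}\kappa_{\sigma,k}e_k(\cK_\sigma)\Bigr)\Bigr)\vol_{g_\sigma},
\qquad \cK_\sigma=1-\sqrt{g_\sigma^{-1}g_{\sigma'}},
\end{equation}
with $m_\sigma>0$ and with the Dirichlet condition $g_o=\eta$. Thus
\eqref{drgt} is the case where $d=0$ and $V$ is a point. We view
$u=(u_\sigma)$ as a function on $\R\times(\R^3\times\Omega)$ and write the field
equations as
\begin{equation}\label{eq}
\cE(u)=0,
\end{equation}
where $\cE$ is the variational derivative of \eqref{action}.

Let $({\mathsf d}u)_\sigma=m_\sigma(u_\sigma-u_{\sigma'})$, with $u_o=0$. The
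matrix ${\mathsf d}$ is invertible, and $M^2={\mathsf d}^*{\mathsf d}$ is the
Dirichlet Laplacian of the tree. We let $M$ be its positive square root. The
linearization of \eqref{eq} at $u=0$ is the Fierz--Pauli system
\begin{equation}\label{FP}
L_0\gamma=-\operatorname{Ein}'(\gamma)-\tfrac12M^2(\gamma-\eta\tr\gamma)=0,
\end{equation}
where $\operatorname{Ein}'$ is the linearized Einstein tensor. If
$\square=\partial_t^2-\Delta_x-\Delta_y$, then \eqref{FP} says that $\gamma$ is
trace free and divergence free and that $(\square+M^2)\gamma=0$.

The system \eqref{eq} contains constraints, some of which appear only after it
is differentiated. We express them as compatibility conditions. We prescribe
\begin{equation}\label{data}
\partial_t^ju(0,\cdot)=u_j,\qquad j=0,1,2,\dots,
\end{equation}
and call the data \emph{compatible} if $\sum t^ju_j/j!$ solves \eqref{eq} as a
formal power series in $t$. This is necessary for a smooth solution to exist.
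We also assume that, for a fixed large $N$,
\begin{equation}\label{small}
\langle x\rangle^N\partial_{x,y}^\beta u_j\in L^2\ \text{ for all }j,\beta,
\qquad
\sum_{j+|\beta|\le N}\|\langle x\rangle^N\partial_{x,y}^\beta u_j\|_{L^2(\R^3\times\Omega)}
\le\varepsilon .
\end{equation}
By a solution we always mean a smooth solution all of whose derivatives are
locally bounded in $t$ with values in $L^2(\R^3\times\Omega)$.

Our main result is that the flat metric is asymptotically stable.

\begin{theorem}\label{thm1}
There are $N$ and $\varepsilon_0>0$, depending only on the action
\eqref{action}, with the following property. If the data are compatible and
satisfy \eqref{small} with $\varepsilon\le\varepsilon_0$, then \eqref{eq},
\eqref{data} has a unique solution for all $t\in\R$, and
\begin{equation}\label{decay}
\sum_{|\beta|\le2}|\partial^\beta u(t,x,y)|\le C\varepsilon(1+|t|+|x|)^{-3/2}.
\end{equation}
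Each $g_\sigma$ is causally geodesically complete. There are solutions
$\gamma_\pm$ of \eqref{FP} such that $u(t)-\gamma_\pm(t)\to0$ in every Sobolev
space as $t\to\pm\infty$. Finally, two such sets of data with the same $u_0$ and
$u_1$ coincide.
\end{theorem}

The second result shows that there are as many compatible data as the linear
theory predicts. For \eqref{drgt}, all five polarizations of the massive
graviton can be prescribed freely.

\begin{theorem}\label{thm2}
There are $N'$ and $\varepsilon_1>0$ with the following property. Let $\gamma$ be
a solution of \eqref{FP} with Schwartz class Cauchy data, and suppose that
$$\sum_{|\beta|\le N'}\|\langle x\rangle^{N'}\partial_{t,x,y}^\beta\gamma(0)\|_2
\le\varepsilon\le\varepsilon_1 .$$
Then \eqref{eq} has a global solution with $\|u(t)-\gamma(t)\|_2\to0$ as
$t\to-\infty$. Its data at $t=0$ satisfy \eqref{small} with $C\varepsilon$ in
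place of $\varepsilon$.
\end{theorem}

The Dirichlet condition is essential for our proof. If $g_o$ is dynamical, as in
bimetric gravity, then the base has a zero mode, and we do not treat that case.
Our constants are not uniform as $m\to0$. Also, the construction loses a finite
number of derivatives, so we do not claim well-posedness in a fixed Sobolev
space.

Decay comes from Klein--Gordon estimates. To sum over the modes of a general base
$\Omega$ we follow the work of Metcalfe, Sogge and Stewart
\cite{MSS} on waveguides. They expand in eigenfunctions of the base and observe
that with a Dirichlet condition every mode solves a Klein--Gordon equation. The
estimates of Klainerman \cite{K85} and H\"ormander \cite{H} hold uniformly in the
mass, so the modes can be summed with a finite loss of derivatives. The resulting
decay is integrable, and no null condition is needed. The loss is repaired by an
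energy estimate for the undecomposed equation. Related decompositions occur in
the Kaluza--Klein stability theorems \cite{ABWY}, \cite{HSW}.

For \eqref{eq} the main difficulty is the energy estimate. Writing \eqref{eq} as
a Klein--Gordon system produces nonlinear terms of order higher than two. We
show instead that in suitable variables and an elliptic gauge, the linearized
equations about any small $u$ form a Hamiltonian system with a coercive energy,
up to an error proportional to $\cE(u)$. This gives an approximate inverse of the
kind used in Nash--Moser theory by Zehnder \cite{Z} and Hamilton \cite{Ham}. As
in \cite{K80}, we run the iteration globally in time.

For the Einstein vacuum equations the stability of Minkowski space is due to
Christodoulou and Klainerman \cite{CK}; see also \cite{LR}, and \cite{LM},
\cite{IP} for massive scalar matter. For a massive graviton, Boulware and Deser
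\cite{BD} found that nonlinear mass terms generally introduce a sixth degree of
freedom with negative energy. Hassan and Rosen \cite{HR} showed that it is absent
for \eqref{drgt}, and theories with several metrics were constructed by
Hinterbichler and Rosen \cite{HiR}. See \cite{dR} for a survey. Counting
constraints does not settle stability. Characteristics can be superluminal
\cite{DW}, and Volkov \cite{V} found spherically symmetric data with arbitrarily
negative energy, while arguing that they are disconnected from the weak field
sector. The closest work on the Cauchy problem that we know of is that of de
Rham, Ko\.zuszek, Tolley and Wiseman \cite{dRKTW} and of Ko\.zuszek and Wiseman
\cite{KW}. For the so-called minimal mass term, the latter give a formulation
which is strongly hyperbolic at Minkowski space, and they conjecture
well-posedness nearby. To our knowledge, global existence for small data without
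symmetry was not known for any choice of the parameters.

Several algebraic ingredients are taken from the physics literature. We use the
St\"uckelberg fields of \cite{AGS} and the coframe form of the potential from
\cite{HiR}. The fact that the leading kinetic term of the St\"uckelberg field
involves only its curl is familiar; see, e.g., \cite{OT}, \cite{KO}. Our gauge is
a massive version of Dirac's \cite{D}. Positivity on the physical modes was used
to prove hyperbolicity of other weakly coupled theories by Kov\'acs and Reall
\cite{KR}.

In \S2 we prove a Klein--Gordon estimate that is uniform in the mass. In \S3 we
transfer it to the waveguide and analyze \eqref{FP}. The approximate inverse is
constructed in \S4, and the theorems are proved in \S5.

\section{Linear estimates in $\R\times\R^3$}

In this section $\Gamma$ denotes any of the vector fields
$$\partial_t,\quad \partial_{x_i},\quad \Omega_{0i}=x_i\partial_t+t\partial_{x_i},
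\quad \Omega_{ij}=x_i\partial_{x_j}-x_j\partial_{x_i}.$$
We put $\rho=(1+t^2+|x|^2)^{1/2}$. The following is a variant of the estimate
used in \cite[\S2]{MSS}. Our gauge is nonlocal, so we cannot assume that the
forcing term is supported in a cone.

\begin{proposition}\label{KG}
Let $\mu\ge\mu_0>0$. Let $F$ be a Schwartz function with compact support in $t$,
and let $w$ be the solution of $(\partial_t^2-\Delta_x+\mu^2)w=F$ that vanishes
for large negative $t$. Then
\begin{align}
\|w(t)\|_2+\|\partial w(t)\|_2&\le C\int_\R\|F(s)\|_2\,ds,\label{KG1}\\
\rho^{3/2}|w(t,x)|&\le C\sum_{|\alpha|\le3}\Bigl(\int_\R\|\Gamma^\alpha F(s)\|_2\,ds
+\|\langle x\rangle\Gamma^\alpha F(t)\|_2\Bigr),\label{KG2}
\end{align}
where $C$ depends only on $\mu_0$.
\end{proposition}

\pf{Proposition \ref{KG}}
The first bound is the energy inequality. It also applies to $\Gamma^\alpha w$,
so \eqref{KG2} follows from Sobolev's lemma when $\rho$ is bounded.

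Suppose that $|x|<|t|$, and let $\Sigma$ be the sheet of the hyperboloid
$t^2-|x|^2={\rm const}$ through $(t,x)$. The energy flux through $\Sigma$
dominates $\frac12\mu^2\int_\Sigma|w|^2dx$ and is at most
$\iint|F\partial_tw|$. Hence
$\|\Gamma^\alpha w\|_{L^2(\Sigma,dx)}\le C\int\|\Gamma^\alpha F\|_2\,ds$. In the
coordinates $x$ on $\Sigma$ we have $\Omega_{0i}=t\partial_{x_i}$. Sobolev's
lemma on a ball of radius $|t|/2$ therefore gives
$$|t|^{3/2}|w(t,x)|\le C\sum_{|\alpha|\le2}\|\Gamma^\alpha w\|_{L^2(\Sigma,dx)},$$
as in \cite[Lemma 7.6.1]{H}. This proves \eqref{KG2} inside the cone.

Now let $R=|x|\ge|t|$. We have $R\partial_t+t\partial_R=\sum(x_i/R)\Omega_{0i}$ and
$$(R\partial_t-t\partial_R)(R\partial_t+t\partial_R)
=R^2\partial_t^2-t^2\partial_R^2+R\partial_R-t\partial_t .$$
Also $R^2\Delta_x=R^2\partial_R^2+2R\partial_R+\sum_{i<j}\Omega_{ij}^2$. It follows
that
$$\mu^2R^2w-(R^2-t^2)\partial_R^2w
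=R^2F+O\Bigl(R\sum_{|\alpha|\le1}|\partial\Gamma^\alpha w|\Bigr).$$
Multiply by $\bar w$ and integrate over $R>|t|$. When the second term is
integrated by parts there is no boundary contribution. We get the nonnegative
term $(R^2-t^2)|\partial_Rw|^2$ and an error $O(R|w||\partial w|)$. Thus
$$\mu^2\|Rw(t)\|_{L^2(R>|t|)}\le \|RF(t)\|_2
+C\sum_{|\alpha|\le1}\|\partial\Gamma^\alpha w(t)\|_2 .$$
Apply this to $\Gamma^\alpha w$, $|\alpha|\le2$, and use Sobolev's lemma on
$[R,R+1]\times S^2$. For $R\ge1$ this bounds $R^2|w(t,x)|$ by the right side of
\eqref{KG2}. \qed

\section{Linear estimates for waveguides $\R\times(\R^3\times\Omega)$}

From now on $\partial=\partial_{t,x,y}$, and the $\partial_y$ are included among
the $\Gamma$. Fix an integer $k\ge d+4$. We shall use the norms
\begin{align*}
\|F\|_{j,s}&=\sup_t\sum_{|\beta|\le j,\ |\alpha|\le2k}
\|\rho^s\partial^\beta\Gamma^\alpha F(t)\|_2,\\
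|u|_{j,s}&=\|u\|_{j,s}+\sum_{|\beta|\le j,\ |\alpha|\le k}
\sup\rho^{s+3/2}|\partial^\beta\Gamma^\alpha u|,
\end{align*}
and the abbreviations
$$\|F\|_{(j)}=\|F\|_{j,3/2},\qquad |u|_j=|u|_{j,0},\qquad
[u]_j=|u|_j+\|L_0u\|_{(j)}.$$
We also put $\cN_j(u)=\sup_t\sum_{|\beta|\le j}\|\partial^\beta u(t)\|_2$. The
letter $r$ denotes a large integer which may increase from line to line but does
not depend on $j$. Constants implicit in $\lesssim$ may depend on $j$.

Let us record the elementary properties of these norms. Translation by $z$ is
bounded on each of them by $C\langle z\rangle^C$. Let $S_\lambda$, $\lambda\ge1$,
be convolution with $\lambda^{n+1}\vartheta(\lambda\,\cdot)$, where
$\vartheta\in C_0^\infty(\{t>0\})$ has integral one and its moments of orders
$1,\dots,i_0$ vanish. By Taylor's formula,
\begin{equation}\label{smooth}
[S_\lambda u]_{j+i}\lesssim\lambda^i[u]_j\quad(i\ge0),\qquad
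[u-S_\lambda u]_j\lesssim\lambda^{-i}[u]_{j+i}\quad(0\le i\le i_0).
\end{equation}
The same holds for the other norms. Since $i_0$ is arbitrary, all of them satisfy
the usual convexity inequalities in $j$. In a product at most one factor can
carry more than $k$ of the $\Gamma$. Hence Leibniz's rule, convexity and
Sobolev's lemma give
\begin{equation}\label{prod}
\|uv\|_{j,s+3/2}\lesssim|u|_j|v|_{0,s}+|u|_0|v|_{j,s},
\qquad |F|_j\lesssim\|F\|_{(j)}.
\end{equation}
In the same way, $|c|_j\lesssim|u|_{j+r}$ if $|u|_r$ is small and $c$ is a smooth
function of finitely many derivatives of $u$ which vanishes when $u=0$.

By a \emph{regular multiplier} we mean a finite sum of operators
$a(D_{x,y})\partial_t^i$, where the matrix $a$ and all its derivatives in the
variable dual to $x$ grow at most like a fixed power of the frequency. The
commutator with $\Gamma$ of such an operator is another one, and a multiplier with
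bounded derivatives is bounded on $L^2(\rho^{2s}dx\,dy)$ uniformly in $t$. So a
regular multiplier is bounded from $\|\cdot\|_{j+l,s}$ to $\|\cdot\|_{j,s}$ for
some $l$. When $a$ and its derivatives are bounded, $a(D_{x,y})$ is bounded with
$l=0$.

\begin{proposition}\label{guide}
Let $F$ be a Schwartz function on $\R\times(\R^3\times\Omega)$ with compact
support in $t$. If $(\square+M^2)w=F$ and $w$ vanishes for large negative $t$,
then $|w|_j\lesssim\|F\|_{j,5/4}$.
\end{proposition}

\pf{Proposition \ref{guide}}
Expand $w$ in an orthonormal basis of eigenfunctions of $M^2-\Delta_y$ on
$\Omega$. Because of the Dirichlet condition the eigenvalues $\mu_i^2$ are bounded
below by a positive constant. Proposition \ref{KG} therefore applies to every
coefficient with the same constant. By Plancherel's theorem and Minkowski's
inequality, \eqref{KG1} and \eqref{KG2} hold for $w$ with $L^2(\Omega)$ norms in
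place of absolute values. Now commute with $\partial^\beta\Gamma^\alpha$ and use
Sobolev's lemma on $\T^d$. This suffices since $k+3+d\le2k$. \qed

\medskip
The next lemma lets us pay for lost derivatives with a small power of $\rho$ and
an energy that involves no weighted vector fields.

\begin{lemma}\label{interp}
For each $l$ there is an $r$ such that for all $j$
$$|u|_{j+l,-1/4}\lesssim|u|_j+\cN_{j+r}(u).$$
\end{lemma}

\pf{Lemma \ref{interp}}
Let $Q$ be the product of $\Omega$ and a unit cube in $\R^{1+3}$ on which
$\rho\approx R$. Let $w=\partial^\beta\Gamma^\alpha u$, with $|\beta|\le j$ and
$|\alpha|\le2k$, and put $l'=l+n$. For $\lambda\ge1$ we have
$$\|w\|_{C^l(Q)}\lesssim\lambda^{l'}\|w\|_{L^2(Q)}
+\lambda^{-i}\|w\|_{H^{l'+i}(Q)}.$$
Take $\lambda^{l'}=R^{1/4}$ and $i=4l'(2k+2)$. The coefficients of $\Gamma$ are
$O(R)$, so
$$R^{-1/4}\|w\|_{C^l(Q)}\lesssim\|w\|_{L^2(Q)}+R^{-2}\|u\|_{H^{j+r}(Q)}.$$
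For the $L^2$ part of the norm, square and sum over the cubes that meet a given
time slice. For the other part, multiply by $R^{3/2}$ and take the supremum. \qed

\medskip
We next put \eqref{FP} in Hamiltonian form. Let $W=(h,A)$, where $h$ is a
symmetric $2$-tensor and $A$ is a $1$-form, both indexed by $V$, and set
$$(\Theta_0W)_{\mu\nu}=h_{\mu\nu}+M^{-1}(\partial_\mu A_\nu+\partial_\nu A_\mu).$$
Below, $\nabla$, $\Delta$, $\dv$ and $\tr$ refer to the $n$ spatial variables
unless we say otherwise. Write $h_{00}=-2\varphi$ and $h_{0i}=B_i$, and let $\bh$
and $\bA$ be the spatial parts of $h$ and $A$. Put
$\bE=\partial_t\bA-\nabla A_0$ and
$$D_tW=(\partial_t\bh,\bE),\qquad D_xW=(h,\nabla h,A,d\bA),$$
where $d\bA$ is the spatial curl. We call a Lagrangian density \emph{admissible}
if it is a quadratic form in $(D_tW,D_xW)$. Thus it contains no time derivative
of $h_{0\mu}$, and $A$ is differentiated only through its space-time curl $dA$.

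In the constant coefficient computations we diagonalize $M$ and treat it as a
positive number. Let $\tau=\tr\bh$, $\omega=\dv\bh-\nabla\tau$ and
$K_{ij}=\frac12(\partial_t h_{ij}-\partial_iB_j-\partial_jB_i)$. After integration
by parts, $\frac12L_0\Theta_0W\cdot\Theta_0W$ becomes the admissible density
\begin{multline*}
\cL_0=|K|^2-(\tr K)^2+2MA_0\tr K+\tfrac12|\bE+MB|^2\\
-\nabla\varphi\cdot(\omega+2M\bA)+M^2\varphi\tau-\cV,
\end{multline*}
where
\begin{multline*}
\cV=\tfrac14|\nabla\bh|^2-\tfrac12|\dv\bh|^2+\tfrac12\dv\bh\cdot\nabla\tau
-\tfrac14|\nabla\tau|^2\\
+\tfrac12|d\bA|^2-M\bA\cdot\omega+\tfrac14M^2(|\bh|^2-\tau^2).
\end{multline*}

Let $\cL$ be an admissible density whose coefficients are close to those of
$\cL_0$. Its Hessian $\mathsf G$ with respect to $D_tW$ is invertible. Put
$\Pi(W)=\partial\cL/\partial(D_tW)$, introduce independent momenta
$\Pi=(\pi,p)$, and write $U=(W,\Pi)$. The Legendre transform $\cH$ is the
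quadratic form for which
\begin{equation}\label{leg}
\Pi\cdot D_tW-\cH(\Pi,D_xW)=\cL-\tfrac12\Pi'\cdot\mathsf G^{-1}\Pi',
\qquad \Pi'=\Pi-\Pi(W).
\end{equation}
The Euler--Lagrange operator of \eqref{leg} is
$$\cA U=J\partial_tU-H'(U),\qquad H=\int(p\cdot\nabla A_0+\cH)\,dx\,dy,$$
where $J$ is the constant skew matrix that pairs $(\bh,\bA)$ with $(\pi,p)$. A
subscript $0$ will indicate the case $\cL=\cL_0$. In that case
$\pi(W)=K+(MA_0-\tr K)\delta$ and $p(W)=\bE+MB$.

For a trace free symmetric tensor $q$ let $\cD(q,\bA)=2\dv q+M\bA$. Then
$$\cD\cD^*=M^2-2\Delta-(2-4/n)\nabla\dv$$
is an isomorphism from $H^{s+2}$ to $H^s$. We write $\bh=q+\psi\delta$ with $q$
trace free, and impose the gauge condition
\begin{equation}\label{gauge}
\chi U=\bigl(\tr\pi,\ \cD(q,\bA)\bigr)=0 .
\end{equation}
Let $\cZ$ be the Hilbert space of those $U$, at a fixed time, that satisfy
\eqref{gauge} and have finite norm
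$$\|U\|_\cZ^2=\|D_xW\|_2^2+\|\Pi\|_2^2+\|\dv p\|_2^2 .$$
For $U\in\cZ$ we can write uniquely $\Pi=\Pi^T+\cD^*z$ with $\cD\Pi^T=0$ and
$z\in H^1$. This splits $\cZ$ into the \emph{dynamical} variables
$X=(q,\bA,\Pi^T)$ and the \emph{auxiliary} variables
$w=(\psi,z,A_0,\varphi,B)$. On $\cZ$ the form $\langle JU,U'\rangle$ involves only
the dynamical variables. It is the usual symplectic form on pairs of elements of
$\ker\cD$.

\begin{proposition}\label{coercive}
The quadratic form $H_0$ is bounded on $\cZ$, and its Hessian in $w$ is an
isomorphism. If $w$ is determined from $X$ by $\partial_wH_0=0$, then
$H_0\ge c\|X\|_\cZ^2$ with $c>0$.
\end{proposition}

\pf{Proposition \ref{coercive}}
On $\cZ$ we have $\dv q=-\frac12M\bA$ and $\omega=-\frac12M\bA-(n-1)\nabla\psi$.
Computing the Legendre transform with $\tr\pi=0$, we find
\begin{multline*}
H_0=\int\Bigl(|\pi|^2+\tfrac12|p|^2-\tfrac n{n-1}M^2A_0^2-A_0\dv p+\cV
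-B\cdot\cD\cD^*z\\
-\varphi\bigl((nM^2-(n-1)\Delta)\psi+\tfrac32M\dv\bA\bigr)\Bigr).
\end{multline*}
This is bounded, since $B,z,\varphi,\psi\in H^1$. The equations
$\partial_wH_0=f$ are triangular. The $B$ and $\varphi$ equations determine $z$
and $\psi$, the $A_0$ equation determines $A_0$, and the $z$ and $\psi$ equations
then determine $B$ and $\varphi$. At each step one inverts a constant, $\cD\cD^*$,
or $nM^2-(n-1)\Delta$.

When $f=0$ we get $z=0$ and $A_0=-\frac{n-1}{2nM^2}\dv p$. The $\varphi$ equation,
multiplied by $\psi$, gives
\begin{equation}\label{psi}
\tfrac32M\int\bA\cdot\nabla\psi=\int\bigl((n-1)|\nabla\psi|^2+nM^2\psi^2\bigr).
\end{equation}
Substituting $\bh=q+\psi\delta$ in $\cV$, we have
\begin{multline*}
\cV=\tfrac14|\nabla q|^2+\tfrac14M^2|q|^2+\tfrac12|d\bA|^2+\tfrac38M^2|\bA|^2\\
+\tfrac{3n-2}4M\bA\cdot\nabla\psi-\tfrac{(n-1)(n-2)}4|\nabla\psi|^2
-\tfrac{n(n-1)}4M^2\psi^2 .
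\end{multline*}
Hence, by \eqref{psi},
\begin{multline*}
H_0=\int\Bigl(|\pi|^2+\tfrac12|p|^2+\tfrac{n-1}{4nM^2}|\dv p|^2
+\tfrac14|\nabla q|^2+\tfrac14M^2|q|^2+\tfrac12|d\bA|^2\\
+\tfrac38M^2|\bA|^2+\tfrac{(n-1)(3n+2)}{12}|\nabla\psi|^2
+\tfrac{n(3n-1)}{12}M^2\psi^2\Bigr).
\end{multline*}
Every term is nonnegative, and together they dominate $\|X\|_\cZ^2$. \qed

\medskip
The gauge is not Lorentz invariant, but it does not affect the dispersion
relation.

\begin{proposition}\label{reduce}
Suppose that all derivatives of $U$ and $\theta$ are locally bounded in $t$ with
values in $L^2$, and that
$$\cA_0U=f+\chi^*\theta,\qquad\chi U=0 .$$
Then $\theta$, $L_0\Theta_0W$ and $(\square+M^2)U$ are obtained from $f$ by regular
multipliers.
\end{proposition}

\pf{Proposition \ref{reduce}}
Write $\widehat W=(W,\Pi(W))$. Let $\iota_0v$ be $\widehat W$ for $W=(v,0)$, and
let $G_0\zeta$ be $\widehat W$ for
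$W=(-\partial_\mu\zeta_\nu-\partial_\nu\zeta_\mu,M\zeta)$. Every $U$ can be written
as
\begin{equation}\label{split}
U=\iota_0v+G_0\zeta+(0,\Pi'),\qquad v=\Theta_0W,\quad\zeta=M^{-1}A .
\end{equation}
In these variables \eqref{leg} is
$\frac12L_0v\cdot v-\frac12\Pi'\cdot\mathsf G^{-1}\Pi'$ modulo a divergence. So
$G_0^*\cA_0=0$ and $\iota_0^*\cA_0U=L_0v$, and the $\Pi$ component of $\cA_0U$ is
$-\mathsf G^{-1}\Pi'$. Since $K_{ij}=\partial_i\partial_j\zeta_0$ for $G_0\zeta$,
\begin{equation}\label{Lambda0}
\Lambda_0\zeta:=\chi G_0\zeta
=\bigl((nM^2-(n-1)\Delta)\zeta_0,\ \cD\cD^*(\zeta_i)\bigr).
\end{equation}
The inverse of $\Lambda_0$ is a regular multiplier. Thus
$\theta=-(\Lambda_0^*)^{-1}G_0^*f$, and therefore $L_0v$ and $\Pi'$, are regular
multipliers applied to $f$.

Now take space-time traces and divergences in \eqref{FP}. With
$\varpi=\dv v-d\tr v$ we get
$$\dv L_0v=-\tfrac12M^2\varpi,\qquad
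\tr L_0v=\tfrac{n-1}2\dv\varpi+\tfrac n2M^2\tr v .$$
These express $\tr v$ and $\dv v$ in terms of $L_0v$. Since
$\operatorname{Ein}'(v)-\frac12\square v$ involves only $\tr v$ and $\dv v$, there
is a constant coefficient differential operator $P_0$ with
\begin{equation}\label{P0}
(\square+M^2)v=P_0L_0v .
\end{equation}
Finally, $\chi U=0$ and \eqref{split} give
$\zeta=-\Lambda_0^{-1}\chi(\iota_0v+(0,\Pi'))$. So $U$ is a regular multiplier
applied to $(v,\Pi')$, and the last assertion follows. \qed

\section{Linear estimates for perturbed metrics}

Let $L=\cE'(u)$, and let $I$ be either $\R$ or $[0,\infty)$. The goal of this
section is the following approximate inverse.

\begin{proposition}\label{inverse}
There are $r$ and $\delta>0$ with the following property. Suppose that
$[u]_j<\infty$ for all $j$, that $|u|_r\le\delta$, and that
$F=1_{\{t\in I\}}\cE(u)$ is smooth. Then there is a $v$, supported in $\{t\in I\}$,
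such that $\|v(t)\|_2\to0$ as $t\to-\infty$ and
\begin{align}
[v]_j&\lesssim\|F\|_{(j+r)}+|u|_{j+r}\|F\|_{(r)},\qquad j=0,1,\dots,\label{tame}\\
\|Lv-F\|_{(0)}&\lesssim\|F\|_{(r)}^2 .\label{quad}
\end{align}
\end{proposition}

We first adapt $\Theta_0$ to the metrics $g_\sigma$. Write ${\mathsf d}=OM$ with
$O$ orthogonal, and let $S_\sigma=(g_\sigma^{-1}g_{\sigma'})^{1/2}$. Given $A$,
define vector fields $Y_\sigma$ by
\begin{equation}\label{defY}
Y_o=0,\qquad
m_\sigma\,g_\sigma\bigl(S_\sigma(Y_\sigma-Y_{\sigma'}),\,\cdot\,\bigr)=(OA)_\sigma .
\end{equation}
The map $A\mapsto Y$ is pointwise, linear and invertible. Put
$$(\Theta W)_\sigma=h_\sigma+\Lie_{Y_\sigma}g_\sigma .$$
When $u=0$ we have $A=MY$ and $\Theta=\Theta_0$.

A coefficient will be called \emph{regular} if it is a smooth function of finitely
many derivatives of $u$. The special form of the potential in \eqref{action} is
used only in the next lemma.

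\begin{lemma}\label{structure}
There is an admissible density $\cL$ with regular coefficients, equal to $\cL_0$
when $u=0$, such that for compactly supported $W$
\begin{equation}\label{second}
\tfrac12\int L\Theta W\cdot\Theta W=\int\cL+\tfrac12\int RW\cdot W .
\end{equation}
Here $R$ is a formally self-adjoint differential operator whose coefficients are
linear combinations, with regular coefficients, of $\cE(u)$ and its derivatives.
The $h$ component of $RW$ is a first order operator applied to $A$.
\end{lemma}

\pf{Lemma \ref{structure}}
Let $\Psi_\sigma(s)$ be the flow of $Y_\sigma-Y_{\sigma'}$. Starting with the
identity at the root, define diffeomorphisms by
$\Phi_\sigma^*=\Phi_{\sigma'}^*\Psi_\sigma^*$, and put
$g_\sigma(s)=\Phi_\sigma(s)^*(g_\sigma+sh_\sigma)$. Then $g'(0)=\Theta W$ and
$$g''(0)=2\Lie_Yh+\Lie_Y^2g+\Lie_{\widetilde Y}g,$$
where $\widetilde Y_\sigma-\widetilde Y_{\sigma'}=[Y_{\sigma'},Y_\sigma]$ and
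$\widetilde Y_o=0$. The second derivative of the action along this curve is
$\int L\Theta W\cdot\Theta W+\int\cE(u)\cdot g''(0)$. We define $R$ by
$\int RW\cdot W=-\int\cE(u)\cdot g''(0)$. It has the stated properties.

It remains to show that the second derivative of each term of \eqref{action} is
the integral of an admissible density with regular coefficients. Once this is
done, the resulting density agrees with $\cL_0$ modulo a divergence when $u=0$,
and we make it equal to $\cL_0$ by subtracting this divergence.

By diffeomorphism invariance, the scalar curvature term can be evaluated at
$g_\sigma+sh_\sigma$. In the form of Arnowitt, Deser and Misner \cite{ADM}, and
after a spatial integration by parts, its density is of first order and contains
no time derivative of $g_{0\mu}$. So its second variation is admissible.

Now consider one edge, with metrics $g$ and $f$ at its ends, and let
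$S=(g^{-1}f)^{1/2}$. The potential $\mathcal U(g,f)$ is a linear combination of the
forms $e_k(S)\vol_g$. We have to consider
$\int\mathcal U(g+sh,\Psi_s^*(f+sh'))$, where $\Psi_s$ is the flow of a vector
field $Z$. By \eqref{defY}, the $1$-form $g(SZ,\cdot)$ is a constant multiple of
$(OA)_\sigma$. For the rest of the proof we call it $A$. The terms that do not
involve $Z$ are algebraic in $h$ and $h'$. Exchanging $g$ and $f$ preserves the
class of potentials, because $e_k(S)\vol_g=e_{n+1-k}(S^{-1})\vol_f$, and it
preserves the symmetric form $g(S\,\cdot\,,\cdot)$. Since the flow can be moved
from $f$ to $g$, the terms containing $h'$ and $Z$ are of the same type as those
containing $h$ and $Z$. So we may assume that $h'=0$.

Let $e^a$ be an orthonormal coframe for $g$. Then $f^a=e^a\circ S$ is one for $f$,
and among nearby orthonormal coframes it is characterized by
\begin{equation}\label{sym}
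e^a\wedge f_a=0 .
\end{equation}
We have $\mathcal U=P(e,f)$, where $P$ is a linear combination of the forms
$$\epsilon_{a_0\dots a_n}f^{a_0}\wedge\dots\wedge f^{a_{k-1}}\wedge
e^{a_k}\wedge\dots\wedge e^{a_n}.$$
Condition \eqref{sym} says that the matrix of $S$ is symmetric. The trace of a
skew matrix times a polynomial in $S$ vanishes. Hence
\begin{equation}\label{stat}
\text{when \eqref{sym} holds, $P$ is stationary under Lorentz rotations of $e$ or of $f$.}
\end{equation}
The mixed second derivative of $P$ has the form
\begin{equation}\label{mixed}
P_{fe}(\delta f,\delta e)=\delta f^a\wedge\delta e^b\wedge Q_{ab},
\qquad Q_{ab}=-Q_{ba},
\end{equation}
where $Q_{ab}$ is an $(n-1)$-form that is polynomial in $e$ and $f$.

Let $D$ be the exterior covariant derivative of the Levi-Civita connection of $f$,
so that $Df^a=0$. Put $\xi^a=f^a(Z)$, so that $A=\xi_ae^a$. Up to a Lorentz
rotation, $\Lie_Zf^a=D\xi^a$. By \eqref{stat} and Stokes' theorem,
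\begin{equation}\label{first}
\frac d{ds}\Big|_{s=0}\int\mathcal U(g,\Psi_s^*f)=\int P_f(D\xi)
=-\int\xi^a\,De^b\wedge Q_{ab}.
\end{equation}
The terms that we need are the derivatives of \eqref{first} in the directions
$\delta g=h$ and $\delta f=\Lie_Zf$. To compute them, vary the coframes by
$$\delta f^a=D\xi^a,\qquad
\delta e^a=\bigl(\tfrac12h^a{}_b+\lambda^a{}_b\bigr)e^b,$$
where the skew matrix $\lambda$ is chosen so as to preserve \eqref{sym}. The
connection form then varies by the contraction of $Z$ with the curvature of $f$,
which is algebraic in $A$. Moreover,
\begin{equation}\label{curl}
e_a\wedge\delta f^a=-dA+\xi_aDe^a .
\end{equation}
The map $\lambda\mapsto\lambda_{ab}e^b\wedge f^a$ is invertible for $f$ near $e$.
So $\lambda$ and $\delta e$ are linear functions of $(h,A,dA)$.

Differentiate \eqref{first}, and integrate by parts in the term containing
$D\delta e$. Apart from quadratic forms in $(h,A,dA)$, which are admissible, three
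kinds of terms remain.

(i) There are terms $c^{\mu\nu\kappa}A_\mu\partial_\nu A_\kappa$ with $c$ regular.
Modulo admissible terms and divergences, $A_\mu\partial_\nu A_\kappa$ is symmetric
in $(\nu,\kappa)$ and skew in $(\mu,\kappa)$. A tensor with both symmetries is
zero, so these terms are admissible modulo divergences.

(ii) There is the term $P_{fe}(D\xi,\lambda e)$. For fixed $e$, condition
\eqref{sym} is linear in $f$, and $P_e(\lambda e)$ vanishes on this linear space by
\eqref{stat}. Hence $P_{fe}(\delta f,\lambda e)$ depends on $\delta f$ only through
$e_a\wedge\delta f^a$. By \eqref{curl} this term is admissible.

(iii) There is the term $P_{fe}(D\xi,\frac12he)$. By \eqref{mixed}, it equals
$c^{\mu\nu\mu'\nu'}h_{\nu\nu'}\partial_{\mu'}A_\mu$ up to algebraic terms, where $c$
is skew in $(\mu,\nu)$ and in $(\mu',\nu')$. If $\mu'\ne0$, we integrate by parts in
space. If $\mu'=0$ and $\mu\ne0$, we first write
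$\partial_tA_\mu=\bE_\mu+\partial_\mu A_0$ and then do the same. If $\mu=\mu'=0$,
then $\nu$ and $\nu'$ are both spatial, and we integrate by parts in time. In each
case the result is admissible. \qed

\medskip
Let $\cA$ be the operator \eqref{leg} for this $\cL$. With $\bD U=(\Pi,D_xW)$ we have
\begin{equation}\label{pert}
\cA=\cA_0-\bD^*c\,\bD,
\end{equation}
where $c$ is a symmetric matrix with $|c|_j\lesssim|u|_{j+r}$. We let $\Theta$ and
$R$ act on $U$ through $W$. As before, let $\iota v=(W,\Pi(W))$ for $W=(v,0)$. Let
$G\zeta=(W,\Pi(W))$ for $W=(-\Lie_\zeta g,A)$, where $A$ corresponds to $Y=\zeta$ in
\eqref{defY}. Then $\Theta\iota v=v$ and $\Theta G=0$, and $\Pi'$ vanishes on the
ranges of $\iota$ and $G$. So \eqref{leg} and \eqref{second} give
\begin{equation}\label{ident}
\iota^*(\cA+R)=L\Theta,\qquad G^*(\cA+R)=0,\qquad(\cA+R)\iota=\Theta^*L .
\end{equation}

\begin{lemma}\label{FPop}
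The components $\bh$, $\bA$, $\pi$ of $G\zeta$ contain no time derivative of
$\zeta$. At times near which $\cE(u)=0$, the same is true of $p$. In particular,
$\Lambda=\chi G$ is a second order operator in the spatial variables alone. Its
coefficients are regular, and it equals \eqref{Lambda0} when $u=0$.
\end{lemma}

\pf{Lemma \ref{FPop}}
The claim is clear for $\bh$ and $\bA$, and $h_{0\mu}$ contains one time
derivative. So $D_tW$, $D_xW$ and $\Pi(W)$ contain at most one time derivative of
$\zeta$. The $\bh$ component of $\cA G\zeta$ is $-\partial_t\pi$ plus a spatial
operator applied to $(\Pi,D_xW)$. By \eqref{ident} it equals the $\bh$ component of
$-RG\zeta$, which is of first order in $\zeta$. Hence $\partial_t\pi$ contains no
second time derivative of $\zeta$, and $\pi$ contains no first one. When $R=0$ the
$\bA$ component gives the same conclusion for $p$. \qed

\medskip
We can now solve the equations in the gauge \eqref{gauge}.

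\begin{lemma}\label{solve}
There are $r$ and $\delta>0$ with the following property. Let $\cA$ be given by
\eqref{pert}, where $c$ is any symmetric matrix with $|c|_j<\infty$ for all $j$ and
$|c|_r\le\delta$. Let $f$ be supported in $\{t\in I\}$, with $\|f\|_{(j)}<\infty$
for all $j$. Then there are $U$ and $\theta$, supported in $\{t\in I\}$, such that
\begin{equation}\label{system}
\cA U=f+\chi^*\theta,\qquad\chi U=0,
\end{equation}
$\|U(t)\|_\cZ\to0$ as $t\to-\infty$, and
\begin{equation}\label{Ubound}
|U|_j+\|\theta\|_{(j)}+\|L_0\Theta_0U\|_{(j)}
\lesssim\|f\|_{(j+r)}+|c|_{j+r}\|f\|_{(r)} .
\end{equation}
\end{lemma}

\pf{Lemma \ref{solve}}
Multiplication by cutoffs of the form $\phi(t/T,x/T)$, $T\ge1$, is uniformly
bounded in the norms $|\cdot|_j$ and $\|\cdot\|_{(j)}$. By the Arzel\`a--Ascoli
theorem, it suffices to prove uniform estimates when $c$ and $f$ have compact
support. Since $\chi\chi^*$ is invertible, \eqref{system} just says that
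$U(t)\in\cZ$ and that $\cA U-f$ annihilates $\cZ$.

We begin with the energy estimate. The form $H-H_0=\frac12\int\bD U\cdot c\,\bD U$
has norm $O(\delta)$ on $\cZ$, and its time derivative has norm
$O(\delta\langle t\rangle^{-3/2})$. By Proposition \ref{coercive}, the equations
for $w$ can be solved in terms of $X$ and $f$. What remains is
$$J\partial_tX=\mathcal Q(t)X+\tilde f .$$
Here $\mathcal Q(t)$ is the Schur complement of the Hessian of $H$. It is symmetric,
bounded and uniformly coercive, and
$\|\partial_t\mathcal Q\|\lesssim\delta\langle t\rangle^{-3/2}$. The term
$\tilde f$ is obtained from $f$ by a bounded operator whose time derivative obeys
the same bound. Since $J$ is skew,
$\langle\mathcal QX+\tilde f,\partial_tX\rangle=0$, and so
$$\frac d{dt}\Bigl(\tfrac12\langle\mathcal QX,X\rangle+\langle\tilde f,X\rangle\Bigr)
=\tfrac12\langle(\partial_t\mathcal Q)X,X\rangle+\langle\partial_t\tilde f,X\rangle .$$
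It follows that
\begin{equation}\label{energy}
\|U(t)\|_\cZ\lesssim\|X(t_0)\|_\cZ+\|f(t_0)\|_{\cZ^*}
+\int_{t_0}^t\|\partial_tf\|_{\cZ^*}\,ds .
\end{equation}
For the solution that vanishes at early times, this gives the assertions about the
support and about $t\to-\infty$.

Translations preserve \eqref{gauge}. So $\partial^\beta U$ solves the same system,
with $f$ replaced by $\partial^\beta f+\bD^*[\partial^\beta,c]\bD U$. Let
$E_j(t)=\sup_{s\le t}\sum_{|\beta|\le j}\|\partial^\beta U(s)\|_\cZ$. Then
$E_0\lesssim\|f\|_{(1)}$, and \eqref{energy} gives
$$E_j(t)\lesssim\|f\|_{(j+1)}+\int_{-\infty}^t\langle s\rangle^{-3/2}
\sum_{i\le j}|c|_{j+1-i}E_i(s)\,ds .$$
By convexity the sum is at most a constant times $|c|_1E_j+|c|_{j+1}E_0$.
Gronwall's inequality now yields
\begin{equation}\label{high}
\cN_j(U)\lesssim\|f\|_{(j+1)}+|c|_{j+1}\|f\|_{(1)} .
\end{equation}
To obtain existence, restrict $U$ and the test functions to spatial frequencies in
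a ball. Then $J$ is boundedly invertible on the dynamical variables, and the system
is an ordinary differential equation. The estimates above do not depend on the
radius of the ball, so we can pass to the limit.

We turn to decay. We have $\cA_0U=f_1+\chi^*\theta$, where
$f_1=f+\bD^*c\,\bD U$ has compact support. By Propositions \ref{reduce} and
\ref{guide}, all the norms $|U|_j$ are finite. Together with \eqref{prod}, they
give, for a fixed $l$,
$$|U|_j\lesssim\|f_1\|_{j+l,5/4}
\lesssim\|f\|_{(j+l)}+|c|_0|U|_{j+l+2,-1/4}+|c|_{j+l+1}|U|_{1,-1/4}.$$
When $j=0$, Lemma \ref{interp} bounds the last two terms by
$C\delta(|U|_0+\cN_r(U))$. If $\delta$ is small we can absorb $|U|_0$, and
\eqref{high} gives $|U|_0\lesssim\|f\|_{(r)}$. When $j\ge1$, we apply Lemma
\ref{interp} with $j-1$ and $l+3$ in place of $j$ and $l$. This gives
$$|U|_j\lesssim\|f\|_{(j+l)}+|U|_{j-1}+\cN_{j+r}(U)+|c|_{j+l+1}\|f\|_{(r)} .$$
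The bound for $|U|_j$ in \eqref{Ubound} follows by induction on $j$, with no
further condition on $\delta$. By \eqref{prod}, $\|f_1\|_{(j)}$ obeys a bound of the
same form. Proposition \ref{reduce} then takes care of $\theta$ and
$L_0\Theta_0U$. \qed

\pf{Proposition \ref{inverse}}
Apply Lemma \ref{solve} with $f=\Theta^*F$, and let $v=\Theta U$. We have
$$L_0v=L_0\Theta_0U+L_0(\Theta-\Theta_0)U,$$
and the coefficients of $\Theta-\Theta_0$ are regular and vanish when $u=0$. So
\eqref{tame} follows from \eqref{Ubound} and \eqref{prod}. Since the derivatives
of $U$ are bounded in $L^2$, interpolation shows that $\|v(t)\|_2\to0$ as
$t\to-\infty$.

Next apply $\iota^*$ and $G^*$ to \eqref{system}. By \eqref{ident},
\begin{equation}\label{resid}
Lv-F=\iota^*(RU+\chi^*\theta),\qquad\Lambda^*\theta=-G^*RU .
\end{equation}
The operators $\nabla^i(\Lambda_0^*)^{-1}$, $i\le2$, are bounded on
$\|\cdot\|_{(2)}$. Hence Lemma \ref{FPop} and \eqref{prod} give
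$$\sum_{i\le2}\|\nabla^i\theta\|_{(2)}\lesssim\|\Lambda^*\theta\|_{(2)}
+\delta\sum_{i\le2}\|\nabla^i\theta\|_{(2)} .$$
The left side is finite by \eqref{Ubound}, so the last term can be absorbed. The
operators $\iota$ and $\chi$ are of first order and $G$ is of second order.
Therefore \eqref{resid} gives $\|Lv-F\|_{(0)}\lesssim\|RU\|_{(4)}$. On the support
of $U$, the coefficients of $R$ are linear in $F$ and its derivatives. So
\eqref{quad} follows from \eqref{prod} and \eqref{Ubound}. \qed

\section{Existence theorems}

Both theorems will follow from the next result. We fix $r$ so large that
Proposition \ref{inverse} holds and so that, by \eqref{prod},
\begin{gather}
\|\cE(u)\|_{(j)}\lesssim[u]_{j+r},\qquad\|\cE'(u)v\|_{(0)}\lesssim[v]_r,\label{E1}\\
\|\cE(u+v)-\cE(u)-\cE'(u)v\|_{(0)}\lesssim[v]_r^2\label{E2}
\end{gather}
whenever $[u]_r$ is small and, in \eqref{E2}, $[v]_r$ is small too.

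\begin{proposition}\label{newton}
Suppose that $[u^0]_j<\infty$ for all $j$, that $1_{\{t\in I\}}\cE(u^0)$ is smooth,
and that $\varepsilon=[u^0]_{18r}$ is sufficiently small. Then there is a $u$ such
that $\cE(u)=0$ for $t\in I$, $u-u^0$ is supported in $\{t\in I\}$, and
$\|u(t)-u^0(t)\|_2\to0$ as $t\to-\infty$. Moreover $[u]_{2r}\lesssim\varepsilon$, and
for each $j$ there is a $j'$ with $[u]_j\lesssim[u^0]_{j'}$.
\end{proposition}

\pf{Proposition \ref{newton}}
This is the usual Nash--Moser argument. Put $\lambda_i=2^{(3/2)^i}$ and $b=5r$, and
take $i_0=16r$ in \eqref{smooth}. Given $u^i$, let $F^i=1_{\{t\in I\}}\cE(u^i)$, let
$v^i$ be given by Proposition \ref{inverse}, and set
$$u^{i+1}=u^i-S_{\lambda_i}v^i .$$
The corrections are smooth and supported in $\{t\in I\}$, so $F^i$ is smooth. We
claim that, for a large constant $C_0$,
\begin{equation}\label{induct}
[u^i]_{2r}\le\delta,\qquad\|F^i\|_{(0)}\le C_0\varepsilon\lambda_i^{-b}.
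\end{equation}
This holds for $i=0$. Suppose that it holds up to $i$.

By \eqref{tame} and \eqref{E1}, $[v^i]_j\lesssim[u^i]_{j+2r}$. So \eqref{smooth} gives
$[u^{i+1}]_j\le C_j\lambda_i^{2r}[u^i]_j$ for $j\ge2r$, and likewise at the earlier
steps. Since $\lambda_0\cdots\lambda_{i-1}\le\lambda_i^2$ and
$C_j^i\lesssim\lambda_i^r$, we obtain
\begin{equation}\label{growth}
\|F^i\|_{(j)}+[v^i]_j\lesssim\lambda_i^b[u^0]_{j+2r}
\end{equation}
for every $j$. Interpolate between \eqref{induct} and \eqref{growth} with $j=16r$,
and use \eqref{tame}. This gives
\begin{equation}\label{low}
\|F^i\|_{(2r)}+[v^i]_r\lesssim C_0\varepsilon\lambda_i^{-3b/4},\qquad
[v^i]_{2r}\lesssim C_0\varepsilon\lambda_i^{-b/2}.
\end{equation}
The second bound is summable, so $[u^{i+1}]_{2r}\lesssim C_0\varepsilon$. Next,
$F^{i+1}$ is the sum of $F^i-\cE'(u^i)v^i$, of $\cE'(u^i)(1-S_{\lambda_i})v^i$, and of
the Taylor remainder \eqref{E2}. Therefore
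$$\|F^{i+1}\|_{(0)}\lesssim(C_0\varepsilon)^2\lambda_i^{-3b/2}
+\lambda_i^{-15r}\lambda_i^b\varepsilon
\lesssim(C_0^2\varepsilon+1)\,\varepsilon\lambda_{i+1}^{-b}.$$
If we first take $C_0$ large and then $\varepsilon$ small, this proves
\eqref{induct} for $i+1$.

Finally, given $j$, interpolate between \eqref{low} and \eqref{growth} with a large
index. We get $[v^i]_j\lesssim\lambda_i^{-b/2}[u^0]_{j'}$ for some $j'$. So $u^i$
converges in all the norms, and the limit has the stated properties. \qed

\pf{Theorem \ref{thm1}}
Take $k=d+4$. If $N$ is large, Borel's construction gives a function $u^0$,
supported in $|t|\le1$, which has the Taylor coefficients \eqref{data}, has all
norms $[u^0]_j$ finite, and satisfies $[u^0]_j\lesssim\varepsilon$ for $j$ up to any
prescribed order. By compatibility, $\cE(u^0)$ vanishes to infinite order at $t=0$.
Proposition \ref{newton} with $I=[0,\infty)$ gives a solution for $t\ge0$, and time
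reversal gives one for $t\le0$. They have the same Taylor series at $t=0$, so
together they form a smooth solution. It satisfies \eqref{decay}.

Along a causal geodesic of $g_\sigma$, the velocity is bounded by a constant times
$|\dot t|$. By \eqref{decay},
$|\frac d{dt}\log|\dot t||\lesssim\varepsilon\langle t\rangle^{-3/2}$. So the velocity
stays bounded and the geodesic is complete.

By \eqref{P0},
\begin{equation}\label{KGu}
(\square+M^2)u=P_0\bigl(L_0u-\cE(u)\bigr).
\end{equation}
The right side is at least quadratic in $u$, so it is integrable in time in every
Sobolev space. Hence $u$ is asymptotic to solutions $\gamma_\pm$ of
$(\square+M^2)\gamma=0$. The functions $L_0\gamma_\pm$ solve the same equation, and
their energy tends to zero because that of $L_0u$ does. Thus $L_0\gamma_\pm=0$.

It remains to prove uniqueness. Let $u+v$ be a second solution on $[t_0,t_1]$, with
$t_1\le t_0+1$ and $v=\partial_tv=0$ at $t_0$, and suppose that $v$ is small. We form
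the operators of \S4 at $u$, so that $R=0$. By Lemma \ref{FPop}, $\Lambda$ is a small
perturbation of $\Lambda_0$. It is therefore invertible from $H^2$ to $L^2$, and its
inverse preserves smoothness. Put
$$U=\iota v+G\zeta,\qquad\zeta=-\Lambda^{-1}\chi\iota v .$$
Then $\chi U=0$ and $\Theta U=v$, and $\cA U=\Theta^*Lv$ by \eqref{ident}. At $t_0$ we
have $\iota v=0$ and $\zeta=0$, so $X(t_0)=0$ by Lemma \ref{FPop}. Also $Lv$ is at
least quadratic in $v$. Taking all suprema over $[t_0,t_1]$, we get from
\eqref{energy} and interpolation that
\begin{equation}\label{uniq}
\sup\|v\|_{H^{-1}}\lesssim\sup\|U\|_\cZ\lesssim\cN_r(v)^2
\lesssim\cN_{2r+2}(v)\,\sup\|v\|_{H^{-1}} .
\end{equation}
If $v$ vanishes to infinite order at $t_0$, we can extend it by zero to the left, so
the constants do not depend on $t_1$. Then $\cN_{2r+2}(v)\to0$ as $t_1\to t_0$, and
\eqref{uniq} shows that $v=0$ near $t_0$. This and time reversal prove uniqueness for
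\eqref{eq}, \eqref{data}. If instead $u$ and $u+v$ are two of the solutions
constructed above, with the same $u_0$ and $u_1$, we use \eqref{uniq} on $[0,1]$. For
$N$ large we have $\cN_{2r+2}(v)\lesssim\varepsilon$, so again $v=0$. \qed

\pf{Theorem \ref{thm2}}
This time take $k=\max(N,d+4)$, with $N$ as in Theorem \ref{thm1}. Split $\gamma$
into two pieces with a cutoff in $t$, and apply Proposition \ref{guide} and its time
reversal. Since $L_0\gamma=0$, this shows that all the $[\gamma]_j$ are finite, and
that $[\gamma]_j\lesssim\varepsilon$ up to any prescribed order if $N'$ is large.
Proposition \ref{newton} with $I=\R$ and $u^0=\gamma$ gives a global solution that is
asymptotic to $\gamma$ as $t\to-\infty$.

To check \eqref{small}, we show by induction on $s=0,\dots,k$ that
\begin{equation}\label{weights}
\langle x\rangle^s\partial^\beta\Gamma^\alpha u(0)\in L^2\qquad
\text{for all $\beta$ and }|\alpha|\le2k-2s .
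\end{equation}
This holds for $s=0$. Assume it for $s$, and let $w=\partial^\beta\Gamma^\alpha u$ with
$|\alpha|\le2k-2s-2$. At $t=0$,
$$|x|^2\partial_t^2w=\sum_i\Omega_{0i}^2w-x\cdot\nabla_xw,$$
so $\langle x\rangle^{s+1}\partial_t^2w\in L^2$. By \eqref{KGu}, $(\square+M^2)w$ is a
sum of products. In each of them one factor satisfies \eqref{weights} and another is
$O(\langle x\rangle^{-3/2})$. Hence
$\langle x\rangle^{s+1}(M^2-\Delta)w(0)\in L^2$. The operator $(M^2-\Delta)^{-1}$ is
bounded on $L^2$ with polynomial weights, so \eqref{weights} holds for $s+1$. Each
step uses only finitely many of the norms $[u]_j$. So if $N'$ is large, the sum in
\eqref{small} is $O(\varepsilon)$. \qed

\end{document}
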